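\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\HH}{H}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
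\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hq}{/\!\!/}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{The homology of the commensurator of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute the homology of the abstract commensurator of a nonabelian free group in all degrees. Its plus construction is an infinite loop space assembled from the $K$-theory of the prime fields and the stable homotopy of the automorphism groups of the finite simple groups. In particular, its rational homology is an exterior algebra with one generator for each nonabelian finite simple group. The proof rests on homological stability for the subgroup of $\Aut(F_n)$ fixing a homomorphism to a finite group.
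\end{abstract}

\section{Introduction}

Let $F$ be a free group of finite rank at least $2$. The {\em abstract commensurator} $\Comm(F)$ is the group of isomorphisms between finite-index subgroups of $F$, two of which are identified if they agree on a finite-index subgroup. It does not depend on the rank of $F$, and it contains $\Aut(K)$ for every finite-index subgroup $K$ of $F$. Galatius \cite{Galatius} determined the stable homology of these subgroups. We determine the homology of $\Comm(F)$ itself.

\p{Earlier work}
Bartholdi--Bogopolski \cite{BB} showed that $\Comm(F)$ is not finitely generated. Barnea--Ershov--Le Boudec--Reid--Vannacci--Weigel \cite{BELRVW} showed that it is not virtually simple, which answered a question of Lubotzky. To our knowledge, none of the groups $\HH_k(\Comm(F))$ with $k \geq 2$ has been computed in the literature, even rationally.

\p{Jordan--H\"older classes}
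Let $S$ be a finite simple group. Given a finite-index inclusion $K' \subset K$, choose a finite-index normal subgroup $N$ of $K$ lying in $K'$. Let $c_S(K:K')$ be the multiplicity of $S$ as a composition factor of $K/N$ minus its multiplicity in $K'/N$. This is independent of $N$ and additive in towers. We therefore get a homomorphism
\[c_S\colon \Comm(F) \rightarrow \Z, \qquad c_S(\phi\colon K_1 \rightarrow K_2) = c_S(F:K_1)-c_S(F:K_2).\]
We claim no originality for these homomorphisms; compare \cite{BELRVW}.

\begin{example}
If $F/K_1 \cong A_5$ and $F/K_2 \cong \Z/60$, then $K_1$ and $K_2$ have the same rank. Any isomorphism $\phi\colon K_1 \rightarrow K_2$ has $c_{A_5}(\phi)=1$.
\end{example}

\p{Rational homology}
Let $A$ be the free abelian group on the isomorphism classes of nonabelian finite simple groups. The $c_S$ assemble to a homomorphism $c\colon \Comm(F) \rightarrow A$, and this accounts for all the rational homology.

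\begin{maintheorem}
\label{thm:rational}
For all $k \geq 0$, the map $c$ induces an isomorphism $\HH_k(\Comm(F);\Q) \cong \wedge^k (A \otimes \Q)$.
\end{maintheorem}

\p{Integral homology}
For a prime $p$, let $B_p$ be the simply connected delooping of $B\mathrm{GL}(\F_p)^+$, so $\pi_{i+1}(B_p) = K_i(\F_p)$ for $i \geq 1$. Write $\prod'$ for the union of the finite subproducts of a family of pointed spaces. Recall that a map is {\em acyclic} if its homotopy fibers have the homology of a point. Our main theorem is the following.

\begin{maintheorem}
\label{thm:integral}
There is an acyclic map
\[B\Comm(F) \longrightarrow {\prod_p}' B_p \times {\prod_S}' \Omega^{\infty}\Sigma^{\infty+1} B\Aut(S)_+,\]
where $p$ ranges over the primes and $S$ over the nonabelian finite simple groups. It induces $c$ on fundamental groups. In particular, it is an isomorphism on integral homology.
\end{maintheorem}

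\p{Consequences}
The low-degree homology can be read off from this.

\begin{corollary}
\label{cor:low}
The following hold.
\begin{itemize}
\item The commutator subgroup of $\Comm(F)$ is $\ker(c)$. It is perfect and rationally acyclic, and its Schur multiplier is
\[\Theta = \bigoplus_p \F_p^{\times} \oplus \bigoplus_S \left(\Z/2 \oplus \Out(S)^{\mathrm{ab}}\right).\]
\item We have $\HH_2(\Comm(F);\Z) \cong \wedge^2 A \oplus \Theta$.
\item For all $n \geq 2$, the inclusion $\Aut(F_n) \rightarrow \Comm(F_n)$ is zero on reduced integral homology.
\end{itemize}
\end{corollary}

\p{Markings}
An element of $\Comm(F)$ passes between free groups of different ranks through finite covers, so we must understand automorphisms that preserve a cover. For a finite group $\Lambda$, let $\cE_n(\Lambda)$ be the groupoid of pairs $(K,\mu)$, where $K$ is free of rank $n$ and $\mu\colon K \rightarrow \Lambda$ is a surjection. Its automorphism groups are the stabilizers in $\Aut(F_n)$ of such surjections. Adjoining a free generator on which $\mu$ is trivial gives a functor $t\colon \cE_n(\Lambda) \rightarrow \cE_{n+1}(\Lambda)$.

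\begin{maintheorem}
\label{thm:stable}
Let $\Lambda$ and $P$ be finite groups, let $R$ be a field, and let $k \geq 0$. For all sufficiently large $n$, the following hold.
\begin{itemize}
\item[(i)] The map $t\colon \HH_k(\cE_n(\Lambda);R) \rightarrow \HH_k(\cE_{n+1}(\Lambda);R)$ is an isomorphism.
\item[(ii)] If $\widetilde{\HH}_i(P;R)=0$ for $i \leq k+1$, then the map $\HH_k(\cE_n(\Lambda \times P);R) \rightarrow \HH_k(\cE_n(\Lambda);R)$ is an isomorphism.
\end{itemize}
\end{maintheorem}

\begin{remark}
Part (i) is the free group counterpart of a theorem of Putman \cite[Theorem C]{Putman} on mapping class groups, which parallels work of Ellenberg--Venkatesh--Westerland \cite{EVW} on braid groups. Our proof uses noetherianity as in \cite{EVW}, and we do not obtain an explicit range. Part (ii) is what a version of Galatius's theorem with background space $B\Lambda$ would predict. Simply connected background spaces are treated by Randal-Williams \cite{RW}. We know no reference for the case we need, so we prove it directly.
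\end{remark}

\p{Proof techniques}
We model $B\Comm(F)$ by a category of free groups equipped with a surjection to a product of finite simple groups. Forgetting the free group, but remembering its rank, gives a functor to a cover of a $Q$-construction. Its fibers are the groupoids $\cE_n(\Lambda)$. Since we can always pass to deeper finite-index subgroups, only the stable homology of the fibers matters. Rationally it vanishes, by Theorem \ref{thm:stable} and Galatius's theorem. Modulo $\ell$ it does not vanish, but it is killed by passing to a cover whose deck group has large $\ell$-part and no mod $\ell$ homology in low degrees.

Using stability to compute the homology of a single self-similar group follows Szymik--Wahl's treatment of the Higman--Thompson groups \cite{SzymikWahl}. Our reduction to products of simple groups adapts Quillen's d\'evissage and rank filtration \cite{QuillenK, QuillenFG}.

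\p{Outline}
Theorem \ref{thm:stable} is proved in \S \ref{sec:markings}. In \S \ref{sec:categories} we construct our categories and identify their homotopy types. We compare them in \S \ref{sec:proof}, which proves Theorems \ref{thm:rational} and \ref{thm:integral} and Corollary \ref{cor:low}.

\p{Conventions}
Free groups are finitely generated, and categories are replaced by skeleta when necessary. Homotopical terms applied to a category refer to its classifying space. We write $X \hq G$ for homotopy orbits. Throughout, $R$ is a field, and homology has coefficients in $R$ unless we say otherwise.

\section{Stability for free groups with markings}
\label{sec:markings}

This section proves Theorem \ref{thm:stable}. In \S \ref{sec:handles} we compare the different ways of adding a handle. Part (i) is proved in \S \ref{sec:stability} and part (ii) in \S \ref{sec:target}.

\subsection{Adding handles}
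\label{sec:handles}

\p{Marked groupoids}
Fix a finite group $E$ and some $s \geq 1$. Let $\cG_s(E)$ be the groupoid of pairs $(\Pi,\varphi)$ as follows:
\begin{itemize}
\item $\Pi$ is a connected groupoid with objects $0,\ldots,s-1$ and free vertex groups, i.e., the fundamental groupoid of a finite connected graph with $s$ marked points; and
\item $\varphi\colon \Pi \rightarrow E$ is a functor.
\end{itemize}
Morphisms are isomorphisms that fix the objects and respect $\varphi$. We compose arrows of $\Pi$ from left to right. The rank of the vertex groups gives a grading on $\HH_k(\cG_s(E))$. Let $\cG_s^{\mathrm{epi}}(E)$ be the union of the components where $\varphi$ maps the vertex group at $0$ onto $E$. Thus $\cG_1^{\mathrm{epi}}(E) = \bigsqcup_n \cE_n(E)$.

\p{Handle operators}
For an object $j$ and $\lambda \in E$, let $a_{j,\lambda}\colon \cG_s(E) \rightarrow \cG_s(E)$ freely adjoin an arrow from $0$ to $j$ with value $\lambda$. These functors commute up to natural isomorphism, so they give commuting operators on homology. Set
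\[t = a_{0,1} \quad \text{and} \quad x = \prod_{\lambda \in E} a_{0,\lambda}.\]
Since $x$ has image in $\cG_s^{\mathrm{epi}}(E)$, we have
\begin{equation}
\label{eqn:epi}
\HH_k(\cG_s^{\mathrm{epi}}(E))[x^{-1}] = \HH_k(\cG_s(E))[x^{-1}].
\end{equation}

\begin{lemma}
\label{lem:nilpotent}
For all $j$ and $\lambda$, we have $(a_{j,\lambda}-t)^{k+1}=0$ on $\HH_k(\cG_s^{\mathrm{epi}}(E))$.
\end{lemma}
\begin{proof}
Write $a = a_{j,\lambda}$. For $(\Pi,\varphi) \in \cG_s^{\mathrm{epi}}(E)$, the set $U$ of arrows from $0$ to $j$ with value $\lambda$ is nonempty. The simplicial set $[p] \mapsto U^{p+1}$ is therefore contractible. Let $X_p$ be the groupoid of tuples $(\Pi,\varphi,u_0,\ldots,u_p)$ with $u_i \in U$. The simplicial groupoid $X_{\bullet}$ realizes to $\cG_s^{\mathrm{epi}}(E)$, so there is a spectral sequence
\[E^1_{pq} = \HH_q(X_p) \Longrightarrow \HH_{p+q}(\cG_s^{\mathrm{epi}}(E)).\]
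Both $a$ and $t$ lift to simplicial self-maps of $X_{\bullet}$ that keep the $u_i$.

Let $u$ be the new arrow of $a\Pi$ and let $y$ be the new loop of $t\Pi$. There is an isomorphism $a\Pi \rightarrow t\Pi$ that is the identity on $\Pi$ and takes $u$ to $y u_0$. It respects $\varphi$ and all the $u_i$, so $a$ and $t$ are naturally isomorphic on each $X_p$. Hence $a-t$ is zero on $E^1$, and thus on $E^{\infty}$. The filtration of $\HH_k$ has $k+1$ steps, and the lemma follows.
\end{proof}

\begin{remark}
Gaifullin \cite{Gaifullin} obtains unipotence of transvections on the homology of the Torelli group from a spectral sequence in a similar way.
\end{remark}

\p{Changing a framing}
Fix an object $j \neq 0$. For $g \in E$, set $g_j = g$ and $g_i=1$ for $i \neq j$. Define $g \cdot \varphi$ to take an arrow $v$ from $i$ to $i'$ to $g_i \varphi(v) g_{i'}^{-1}$. This is an action of $E$ on $\cG_s(E)$ that commutes with $x$. We call it {\em changing the framing at $j$}.

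\begin{lemma}
\label{lem:framing}
Changing the framing at $j$ acts trivially on $\HH_k(\cG_s(E))[x^{-1}]$.
\end{lemma}
\begin{proof}
Fix $g \in E$ and set $b = a_{j,1}a_{0,g}$. The groupoid $b\Pi$ has a new arrow $u$ from $0$ to $j$ with value $1$ and a new loop $y$ at $0$ with value $g$. Set $w_j = u^{-1}yu$, and let $w_i$ be the identity for $i \neq j$. Let $\theta$ be the automorphism of $b\Pi$ taking an arrow $v$ from $i$ to $i'$ to $w_i v w_{i'}^{-1}$. It is natural in $\Pi$, and $\varphi \circ \theta = g \cdot \varphi$. Thus $g \circ b \cong b$, so $g$ acts trivially on the image of $b$ in homology.

Inverting $x$ inverts $t$ and $a_{0,g}$. By \eqref{eqn:epi} and Lemma \ref{lem:nilpotent}, it also inverts $a_{j,1}$. So $b$ is surjective on the localization.
\end{proof}

\subsection{Stability}
\label{sec:stability}

In this section $s=1$, and we write $a_{\lambda} = a_{0,\lambda}$.

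\p{The degree theorem}
The spine of Auter space is the contractible complex whose vertices are the marked basepointed graphs of rank $n$. A simplex is such a graph together with a flag of forests. The {\em degree} of a graph is the sum of $\mathrm{valence}(v)-2$ over the vertices $v$ other than the basepoint, all of which have valence at least $3$. Hatcher--Vogtmann \cite{HVCerf} proved that the subcomplex $D_{n,d}$ spanned by the graphs of degree at most $d$ is $(d-1)$-connected.

\begin{proposition}
\label{prop:fg}
For each $k$, the module $\HH_k(\cG_1(E))$ is finitely generated over the polynomial ring $R[a_{\lambda} : \lambda \in E]$.
\end{proposition}
\begin{proof}
Each rank contributes a finite-dimensional space, so we may ignore ranks below $2$. The rank $n$ part of $\cG_1(E)$ is $\Hom(F_n,E) \hq \Aut(F_n)$. By the degree theorem, it has the same $\HH_k$ as
\[\left(D_{n,k+1} \times \Hom(F_n,E)\right) \hq \Aut(F_n).\]
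Filter this by the skeleta of $D_{n,k+1}$ and sum over $n$. Wedging on a loop at the basepoint preserves degree, so we get a spectral sequence of $R[a_{\lambda}]$-modules. This ring is noetherian, so it is enough to show that each $E^1_{pq}$ is finitely generated.

Every graph is the wedge of some number $j$ of loops at the basepoint with a graph $C$ that has no such loops. Each edge of $C$ meets a vertex other than the basepoint, so only finitely many $C$ have degree at most $k+1$. Forests contain no loops. The stabilizer of a simplex is therefore $\Aut(C,\text{flag}) \times (\Z/2 \wr \Sigma_j)$. It follows that $E^1_{pq}$ is a finite sum of modules $\HH_q(Z \times W)$, where $Z$ is a finite groupoid and
\[W = \bigsqcup_{j \geq 0} E^j \hq (\Z/2 \wr \Sigma_j) \simeq \prod_{\{\lambda,\lambda^{-1}\}} \bigsqcup_{j \geq 0} B(C_{\lambda} \wr \Sigma_j).\]
Here $C_{\lambda}=\Z/2$ if $\lambda^2=1$, and $C_{\lambda}$ is trivial otherwise. The operator $a_{\lambda}$ stabilizes the factor indexed by $\{\lambda,\lambda^{-1}\}$. The groups $C_{\lambda} \wr \Sigma_j$ are homologically stable \cite{Nakaoka, HatcherWahl}, so the K\"unneth formula gives finite generation.
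\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}(i)]
Take $E = \Lambda$. The submodule $M = \bigoplus_n \HH_k(\cE_n(E))$ of $\HH_k(\cG_1(E))$ is finitely generated over $R[a_{\lambda}]$ by Proposition \ref{prop:fg}. Each $a_{\lambda}-t$ is nilpotent on $M$ by Lemma \ref{lem:nilpotent}, so $M$ is finitely generated over $R[t]$. On a finitely generated graded $R[t]$-module, $t$ is an isomorphism in large degrees.
\end{proof}

The operator $x - t^{|E|}$ is nilpotent on $M$, so $M[x^{-1}] = M[t^{-1}]$. Together with \eqref{eqn:epi}, this shows that for large $n$ the natural map
\begin{equation}
\label{eqn:localize}
\HH_k(\cE_n(E)) \longrightarrow \left(\HH_k(\cG_1(E))[x^{-1}]\right)_n
\end{equation}
is an isomorphism.

\subsection{Changing the target}
\label{sec:target}

We compare $\Lambda \times P$ with $\Lambda$ by cutting the $P$-bundle along more and more edges until it lives on a set of points.

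\p{Splittings}
For $n \geq 2$, a {\em splitting} $\sigma$ of $F_n$ is an $F_n$-tree with a base vertex $v_0$, trivial edge stabilizers, no inversions, and finite quotient graph, taken up to based equivariant isomorphism. We require vertices with trivial stabilizer to have valence at least $3$, or at least $2$ if they lie in the orbit of $v_0$. The {\em edges} of $\sigma$ are those of the quotient graph, and we allow the splitting with no edges. Write $\tau \leq \sigma$ if $\tau$ is obtained from $\sigma$ by collapsing edges. Call $\sigma$ {\em simple} if all its vertex stabilizers are trivial.

Splittings are the same as sphere systems in a once-punctured $\#_n (S^1 \times S^2)$. We use the following standard facts; see \cite{CV, Hatcher, HVOut, CHKV}.
\begin{itemize}
\item[(S1)] The splittings $\tau \leq \sigma$ correspond bijectively to the sets of edges of $\sigma$.
\item[(S2)] For every $\sigma$, the poset of simple splittings $\tau \geq \sigma$ is contractible. It is a product of spines of Outer spaces with marked points.
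\item[(S3)] Let $G_{\sigma}$ be the stabilizer of $\sigma$ in $\Aut(F_n)$, and let $G^0_{\sigma}$ be the subgroup acting trivially on the quotient graph. Then $G^0_{\sigma} = \prod_v \Aut(\Pi_v)$, the product being over the vertices of the quotient graph. Here $\Pi_v$ is the connected groupoid with the vertex group of $v$ and with one object for each half-edge at $v$, plus an extra object $0$ when $v$ is the base vertex. Automorphisms are required to fix the objects.
\end{itemize}

\p{Cut bundles}
For a splitting $\sigma$, let $Y_{\sigma}$ be the groupoid of triples $(\mu,\xi,f)$ as follows:
\begin{itemize}
\item $\mu \in \Hom(F_n,\Lambda)$; and
\item $\xi = (\xi_v)$ is an $F_n$-equivariant family of right $P$-torsors over the vertices of the tree; and
\item $f$ is a point of $\xi_{v_0}$.
\end{itemize}
If $\sigma$ has no edges, then $Y_{\sigma} \simeq \Hom(F_n,\Lambda \times P)$. If $\sigma$ is simple with $m$ orbits of vertices, then $Y_{\sigma} \simeq \Hom(F_n,\Lambda) \times (BP)^{m-1}$. For $\tau \leq \sigma$, pulling back along the collapse gives a functor $Y_{\tau} \rightarrow Y_{\sigma}$. For $0 \leq p \leq \infty$, define
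\[\cY^p = \bigsqcup_{n \geq 2} \left(\operatorname*{hocolim}_{\text{$\sigma$ with at most $p$ edges}} Y_{\sigma}\right) \hq \Aut(F_n).\]
Thus $\cY^0$ is the part of $\cG_1(\Lambda \times P)$ of rank at least $2$. The operator $x$ for $E = \Lambda \times P$ extends to each $\cY^p$: add the new generators to the stabilizer of $v_0$, and use $f$ to make them act on $\xi_{v_0}$.

\begin{proof}[Proof of Theorem \ref{thm:stable}(ii)]
Assume that $\widetilde{\HH}_i(P)=0$ for $i \leq k+1$. Forgetting everything except $\mu$ gives a map $\cY^{\infty} \rightarrow \cG_1(\Lambda)$.

\begin{claim}
\label{claim:top}
In each rank $n \geq 2$, this map is an isomorphism on $\HH_k$.
\end{claim}
\begin{proof}[Proof of claim]
By (S2), the simple splittings are homotopy cofinal and form a contractible poset. We can thus compute the homotopy colimit using only simple splittings. For these, the map $Y_{\sigma} \rightarrow \Hom(F_n,\Lambda)$ is an isomorphism on homology in degrees at most $k+1$. The claim follows by taking homotopy colimits and then homotopy orbits.
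\end{proof}

\begin{claim}
\label{claim:layers}
For $p \geq 1$ and $i \leq k+1$, we have $\HH_i(\cY^p,\cY^{p-1})[x^{-1}]=0$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\sigma$ have $p$ edges. For an edge $e$, let $I_e$ be the set of isomorphisms between the torsors at the two ends of a lift of $e$. The sets $I_e$ form a covering space of $Y_{\sigma}$. For $\tau \leq \sigma$, the groupoid $Y_{\tau}$ is the fiber product of these covers over the edges collapsed in $\tau$. The total cofiber of the cube $\tau \mapsto Y_{\tau}$ from (S1) thus has $i$th homology $\HH_{i-p}(Y_{\sigma};\cL_{\sigma})$, where
\[\cL_{\sigma} = \bigotimes_e \ker(R[I_e] \rightarrow R).\]
It follows that $\HH_i(\cY^p,\cY^{p-1})$ is the sum over the orbits of such $\sigma$ of the groups $\HH_{i-p}(Y_{\sigma} \hq G_{\sigma};\cL_{\sigma})$, with the coefficients twisted by the sign of the permutation of the edges.

Fix $\sigma$ and consider its images under the powers of $x$. These have the same quotient graph, and differ only in the rank of the base vertex group. In particular, $G_{\sigma}/G^0_{\sigma}$ does not change. By the Hochschild--Serre spectral sequence, it is enough to prove that
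\begin{equation}
\label{eqn:goal}
\operatorname*{colim}_x \HH_j(Y_{\sigma} \hq G^0_{\sigma};\cL_{\sigma}) = 0 \qquad (j \leq k).
\end{equation}

Let $X$ be the cover of $Y_{\sigma}\hq G^0_{\sigma}$ on which we trivialize the $P$-torsor at each half-edge and the $\Lambda$-bundle over each edge. It is a principal bundle with group $D = P^{2p} \times \Lambda^p$, and $\cL_{\sigma}$ is trivial on it. By (S3),
\[X \simeq \prod_v \Hom(\Pi_v,\Lambda \times P) \hq \Aut(\Pi_v).\]
The factor for the base vertex is a graded piece of some $\cG_s(\Lambda \times P)$, and $x$ acts on this factor alone.

Since $p \geq 1$, there is a half-edge $z$ at the base vertex. Let $P_z$ be the corresponding direct factor of $D$. It acts on $X$ by changing the framing at $z$. Lemma \ref{lem:framing} and the K\"unneth formula show that it acts trivially on $V_q = \operatorname{colim}_x \HH_q(X)$. As a $P_z$-module, the fiber $L$ of $\cL_{\sigma}$ is a sum of copies of the augmentation ideal $I$ of $R[P]$. For $j \leq k$ we have $\HH_j(P;I) \cong \HH_{j+1}(P)=0$. Hence $\HH_j(P_z;V_q \otimes L)=0$ for $j \leq k$ and all $q$, and so $\HH_j(D;V_q \otimes L)=0$ in the same range. The spectral sequence of the cover $X$ now gives \eqref{eqn:goal}.
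\end{proof}

Claims \ref{claim:top} and \ref{claim:layers} show that $\HH_k(\cG_1(\Lambda \times P)) \rightarrow \HH_k(\cG_1(\Lambda))$ is an isomorphism after inverting $x$. On the target, $x$ acts as the $|P|$th power of the corresponding operator for $\Lambda$, which has the same localization. The theorem follows from \eqref{eqn:localize}.
\end{proof}

\begin{corollary}
\label{cor:rational}
Let $\Lambda$ be a finite group and let $k \geq 0$. For large $n$, the groupoid $\cE_n(\Lambda)$ is connected and $\HH_q(\cE_n(\Lambda);\Q)=0$ for $0<q\leq k$.
\end{corollary}
\begin{proof}
Finite groups are rationally acyclic, so Theorem \ref{thm:stable}(ii) identifies the rational homology of $\cE_n(\Lambda)$ in degrees at most $k$ with that of $\cE_n(1) \simeq B\Aut(F_n)$. Galatius \cite{Galatius} proved that $\HH_q(\Aut(F_n);\Q)=0$ for $q>0$ and $n \gg q$.
\end{proof}

\section{Categories of subquotients}
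\label{sec:categories}

We now build the two sides of Theorem \ref{thm:integral}. After some preliminaries in \S \ref{sec:semisimple}, we treat the target in \S \ref{sec:Q} and the source in \S \ref{sec:comm}.

\subsection{Semisimple groups}
\label{sec:semisimple}

Call a finite group {\em semisimple} if it is a direct product of simple groups, abelian ones included. Its {\em length} is the number of factors. Subnormal subgroups of a semisimple group are direct factors. A subdirect product of semisimple groups is semisimple, since a finite group is semisimple exactly when its maximal normal subgroups intersect trivially.

\p{Subquotients}
For any finite group $\Lambda$, let $J(\Lambda)$ be the set of pairs $(H,N)$, where $H$ is subnormal in $\Lambda$ and $N$ is normal in $H$ with $H/N$ semisimple. Order it by setting $(H,N) \leq (H',N')$ if $N \subset N' \subset H' \subset H$. Quillen's proof of d\'evissage \cite[\S 5]{QuillenK} carries over to this setting.

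\begin{lemma}
\label{lem:devissage}
For every finite group $\Lambda$, the poset $J(\Lambda)$ is contractible.
\end{lemma}
\begin{proof}
This is clear if $\Lambda=1$. Otherwise, let $\Lambda'$ be a maximal normal subgroup and define
\[r(H,N) = (H \cap \Lambda', N \cap \Lambda') \quad \text{and} \quad r'(H,N) = (H,N \cap \Lambda').\]
The group $(H \cap \Lambda')/(N \cap \Lambda')$ is isomorphic to a normal subgroup of $H/N$. The group $H/(N \cap \Lambda')$ is a subdirect product of $H/N$ and a subnormal subgroup of $\Lambda/\Lambda'$. Both are thus semisimple, so $r$ and $r'$ are order-preserving self-maps of $J(\Lambda)$. We have $r' \leq \mathrm{id}$ and $r' \leq r$, and $r$ retracts $J(\Lambda)$ onto $J(\Lambda')$. The lemma follows by induction on $|\Lambda|$.
\end{proof}

\subsection{The $Q$-construction}
\label{sec:Q}

\p{Category}
Let $\cQ$ be the category of semisimple groups in which a morphism $\Lambda \rightarrow \Lambda'$ is a pair $(H,q)$ consisting of a normal subgroup $H$ of $\Lambda$ and a surjection $q\colon H \rightarrow \Lambda'$. The composite of $(H,q)$ and $(H',q')$ is $(q^{-1}(H'),q' \circ q)$. The {\em index} $[\Lambda:H]$ of a morphism is multiplicative.

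Let $\cW$ be the associated cover of $\cQ$. Its objects are pairs $(\Lambda,e)$ with $e \in \Q_{>0}$, and a morphism $(\Lambda,e) \rightarrow (\Lambda',e')$ is a morphism of $\cQ$ of index $e'/e$.

\begin{proposition}
\label{prop:target}
The space $B\cW$ is homotopy equivalent to the target in Theorem \ref{thm:integral}. Its fundamental group is $A$, where the $S$-coordinate is induced by the functor $\cW \rightarrow \Z$ taking $(H,q)$ to the multiplicity of $S$ in $\Lambda/H$.
\end{proposition}
\begin{proof}
A semisimple group is canonically the product of its isotypic parts. So $\cQ$ is the restricted product over all finite simple groups $S$ of the full subcategories $\cQ_S$ on the powers of $S$.

For $S=\Z/p$, the category $\cQ_S$ is opposite to Quillen's $Q$-construction on $\F_p$-vector spaces. Its fundamental group is $\Z$ and its universal cover is $B_p$.

For nonabelian $S$, normal subgroups of $S^j$ have unique complements. A morphism $\Lambda \rightarrow \Lambda'$ is thus a decomposition $\Lambda = N \times \Lambda'' \times N'$ together with an isomorphism $\Lambda'' \cong \Lambda'$. Edgewise subdivision \cite[\S 1.9]{Waldhausen} identifies $B\cQ_S$ with the bar construction on $\bigsqcup_j B(\Aut(S) \wr \Sigma_j)$. By the Barratt--Priddy--Quillen--Segal theorem \cite{Segal}, this is $\Omega^{\infty}\Sigma^{\infty+1}B\Aut(S)_+$.

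In both cases $\pi_1(B\cQ_S) = \Z$ is generated by the loop formed by the two morphisms $S \rightarrow 1$, and this loop has index $|S|$. The index homomorphism $\pi_1(B\cQ) \rightarrow \Q_{>0}$ therefore restricts to an isomorphism on the summand coming from the groups $\Z/p$. So $B\cW$ is connected, and its fundamental group projects isomorphically to $A$.

Finally, a connected H-space with free abelian fundamental group is equivalent to the product of its universal cover with a restricted product of circles. Applying this to $B\cW$ and to $B\cQ_S$ for each nonabelian $S$ gives the proposition.
\end{proof}

\p{Shifts}
Call a set $\cS$ of isomorphism classes of finite simple groups {\em admissible} if it contains $\Z/2$. For $n \geq 1$, let $\cW_{\cS}(n)$ be the full subcategory of $\cW$ on the pairs $(\Lambda,e)$ such that all factors of $\Lambda$ lie in $\cS$ and $e$ is an integer that is at least $n$. We omit $\cS$ when it contains every simple group.

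For $P \in \cS$, define endofunctors of $\cW_{\cS}(n)$ by
\[\Phi_P(\Lambda,e) = (\Lambda \times P,e) \quad \text{and} \quad \Sh_{|P|}(\Lambda,e) = (\Lambda,|P|e).\]
There are natural transformations
\begin{equation}
\label{eqn:alphabeta}
\mathrm{id} \stackrel{\alpha}{\longleftarrow} \Phi_P \stackrel{\beta}{\longrightarrow} \Sh_{|P|},
\end{equation}
where $\alpha$ takes the quotient by $P$ and $\beta$ passes to the subgroup $\Lambda \times 1$. In particular, $\Sh_{|P|}$ is homotopic to the identity.

\begin{lemma}
\label{lem:shift}
For admissible $\cS$, the inclusion $\cW_{\cS}(n) \rightarrow \cW_{\cS}(1)$ is a homotopy equivalence. So is the inclusion $\cW(1) \rightarrow \cW$.
\end{lemma}
\begin{proof}
A large power of $\Sh_2$ is a homotopy inverse to the first inclusion. For the second, $\cW$ is the increasing union of the full subcategories where $e \in \frac{1}{m!}\Z$. After rescaling $e$, each of these is $\cW(1)$, and the inclusions between them are composites of functors $\Sh_p$ with $p$ prime.
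\end{proof}

\p{Length filtration}
The next lemma says that low-degree homology only sees groups of small length. It is a version of Quillen's rank filtration \cite{QuillenFG}.

\begin{lemma}
\label{lem:length}
Let $\cM$ be a functor from $\cW_{\cS}(n)$ to $R$-vector spaces, and let $\cW^{\leq r}$ be the full subcategory of $\cW_{\cS}(n)$ on the objects of length at most $r$. Then $\HH_p(\cW^{\leq r};\cM) \rightarrow \HH_p(\cW_{\cS}(n);\cM)$ is an isomorphism for $p<r$.
\end{lemma}
\begin{proof}
Morphisms do not increase length, and those that preserve it are isomorphisms. The category of objects under $(\Lambda,e)$ is equivalent to $J(\Lambda)$. Let $J^{\circ}(\Lambda)$ be the complement of its least element. The chain complex of the pair $(\cW^{\leq m},\cW^{\leq m-1})$ is then quasi-isomorphic to the sum over the objects $(\Lambda,e)$ of length $m$ of the complexes
\[C_{\ast}\left(\Aut(\Lambda);\ \cM(\Lambda,e) \otimes C_{\ast}(J(\Lambda),J^{\circ}(\Lambda))\right).\]
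Now, $J(\Lambda)$ is the poset of intervals in the lattice of normal subgroups of $\Lambda$. For $m \geq 1$, the group $\HH_i(J(\Lambda),J^{\circ}(\Lambda))$ is therefore the $(i-2)$nd reduced homology of the proper part of this lattice. The lattice is complemented and modular of rank $m$, so by Folkman's theorem \cite{Folkman} this group vanishes unless $i=m$. Thus $\HH_i(\cW^{\leq m},\cW^{\leq m-1};\cM)=0$ for $i<m$, which implies the lemma.
\end{proof}

\subsection{The commensurator}
\label{sec:comm}

\p{Subnormal inclusions}
For a free group $K$, set $e(K) = \rk(K)-1$. If $K'$ has finite index in $K$, then $e(K') = [K:K']e(K)$. Call $K'$ an {\em $\cS$-subgroup} of $K$ if it is joined to $K$ by a finite subnormal series with quotients in $\cS$.

The intersection of two $\cS$-subgroups of $K$ is an $\cS$-subgroup of both. Indeed, intersecting the series for one of them with the other replaces each quotient by a subnormal subgroup of itself. In particular, the normal core of an $\cS$-subgroup is an $\cS$-subgroup.

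Let $\cC_{\cS}(n)$ be the category of free groups $K$ with $e(K) \geq n$, in which a morphism $K \rightarrow K'$ is an isomorphism from $K'$ onto an $\cS$-subgroup of $K$. As before, we omit $\cS$ when it contains every simple group.

\begin{lemma}
\label{lem:comm}
We have $B\cC(1) \simeq B\Comm(F)$.
\end{lemma}
\begin{proof}
Consider the category of pairs $(K,\gamma)$, where $K \in \cC(1)$ and $\gamma$ is the germ of an isomorphism between finite-index subgroups of $K$ and $F$. Its morphisms are those of $\cC(1)$ that respect $\gamma$. Its classifying space is a principal $\Comm(F)$-bundle over $B\cC(1)$, so we must show that it is contractible.

Roots in free groups are unique, so a homomorphism between free groups is determined by its germ. Our category is thus a preorder. Given $(K_1,\gamma_1)$ and $(K_2,\gamma_2)$, use $\gamma_2^{-1}\gamma_1$ to identify a common finite-index subgroup $L$ of $K_1$ and $K_2$. Let $N_1$ be the core of $L$ in $K_1$, and let $N_2$ be the core of $N_1$ in $K_2$. Then $N_2$ is normal in $K_2$ and in $N_1$, so it is subnormal in both $K_i$. The preorder is therefore directed, and hence contractible.
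\end{proof}

\p{Adding markings}
Let $\cD_{\cS}(n)$ be the category whose objects are surjections $\mu\colon K \rightarrow \Lambda$ with $K$ free and $(\Lambda,e(K)) \in \cW_{\cS}(n)$. A morphism to $\mu'\colon K' \rightarrow \Lambda'$ consists of a morphism $(H,q)\colon \Lambda \rightarrow \Lambda'$ of $\cQ$ and an isomorphism $\iota\colon K' \rightarrow \mu^{-1}(H)$ with $\mu' = q \circ \mu \circ \iota$. There are forgetful functors
\[\cC_{\cS}(n) \longleftarrow \cD_{\cS}(n) \longrightarrow \cW_{\cS}(n).\]

\begin{lemma}
\label{lem:marked}
For admissible $\cS$, the functors $\cD_{\cS}(n) \rightarrow \cC_{\cS}(n)$ and $\cC_{\cS}(n) \rightarrow \cC_{\cS}(1)$ and $\cD_{\cS}(n) \rightarrow \cD_{\cS}(1)$ are homotopy equivalences.
\end{lemma}
\begin{proof}
We apply Quillen's Theorem A \cite{QuillenK} to the first two. The third then follows.

For the first functor, the comma category under $K_0$ is equivalent to the poset of pairs $(K,N)$, where $K$ is an $\cS$-subgroup of $K_0$ and $K/N$ is semisimple with factors in $\cS$. This is the directed union of the posets $J(K_0/N_0)$ as $N_0$ ranges over the normal $\cS$-subgroups of $K_0$. It is contractible by Lemma \ref{lem:devissage}.

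For the second, the comma category under $K_0$ is equivalent to the poset of $\cS$-subgroups $K$ of $K_0$ with $e(K) \geq n$. It is nonempty since $\Z/2 \in \cS$, and it is closed under intersections, so it is contractible.
\end{proof}

\section{The homology of the commensurator}
\label{sec:proof}

By Lemmas \ref{lem:shift}, \ref{lem:comm}, and \ref{lem:marked}, we have a map
\begin{equation}
\label{eqn:themap}
B\Comm(F) \simeq B\cD(1) \longrightarrow B\cW(1) \simeq B\cW.
\end{equation}
This section proves that it is acyclic. In \S \ref{sec:kill} we show how to kill the torsion in the homology of the fibers, and in \S \ref{sec:final} we assemble the proof.

\subsection{Killing torsion}
\label{sec:kill}

Fix a prime $\ell$ and some $k \geq 0$, and take $R = \F_{\ell}$. Choose $a$ such that $\ell^a > \max(k,3)$ and $a(\ell-1) > 2(k+1)$. Set
\[P = \PSL_2(\F_{\ell^a}).\]
This is a simple group whose order is divisible by $\ell^a$. The following is proved by Quillen's weight argument \cite{QuillenFinite}.

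\begin{lemma}
\label{lem:P}
We have $\widetilde{\HH}_i(P;\F_{\ell})=0$ for $i \leq k+1$.
\end{lemma}
\begin{proof}
A Sylow $\ell$-subgroup of $P$ is the additive group $U$ of $\F_{\ell^a}$. The diagonal matrix with entries $z$ and $z^{-1}$ acts on $U$ as multiplication by $z^2$, and $\HH^{\ast}(P)$ injects into the invariants of this action on $\HH^{\ast}(U)$. After extending scalars, $\HH^{\ast}(U)$ is generated by eigenvectors of positive degree with characters $z^{-2\ell^j}$. An invariant monomial of degree $i>0$ thus expresses a positive multiple of $\ell^a-1$ as a sum of at most $2i$ powers of $\ell$. The base $\ell$ digits of such a multiple sum to at least $a(\ell-1)$, so $i > k+1$.
\end{proof}

\p{Passing to the cover}
The morphisms \eqref{eqn:alphabeta} induce functors
\[\cE_{e+1}(\Lambda) \stackrel{\alpha}{\longleftarrow} \cE_{e+1}(\Lambda \times P) \stackrel{\beta}{\longrightarrow} \cE_{|P|e+1}(\Lambda).\]
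The first forgets the map to $P$, and the second restricts to its kernel.

\begin{proposition}
\label{prop:kill}
Fix a semisimple group $\Lambda$. For large $e$ and $0<q \leq k$, the functor $\alpha$ induces an isomorphism on $\HH_q(-;\F_{\ell})$, and $\beta$ induces the zero map.
\end{proposition}
\begin{proof}
The statement about $\alpha$ follows from Theorem \ref{thm:stable}(ii) and Lemma \ref{lem:P}.

For $\beta$, fix a surjection $\nu\colon F_s \rightarrow P$ and write $\cE = \cE_{e+1-s}(\Lambda)$. Let $\psi\colon \cE \rightarrow \cE_{e+1}(\Lambda \times P)$ take $(K,\mu)$ to $K \ast F_s$, marked by $(\mu,1)$ on $K$ and by $(1,\nu)$ on $F_s$. We have $\alpha \circ \psi = t^s$. By Theorem \ref{thm:stable}(i), it follows that $\psi$ is an isomorphism on $\HH_q$ for large $e$. It is thus enough to prove that $\beta \circ \psi$ is zero on $\HH_q$.

Choose coset representatives $w_g \in F_s$ for $\ker(\nu)$, one for each $g \in P$. The kernel of $K \ast F_s \rightarrow P$ is the free product of $\ker(\nu)$ and the groups $w_g K w_g^{-1}$. The map to $\Lambda$ is trivial on $\ker(\nu)$ and is $\mu$ on each copy of $K$. Automorphisms of $K$ act diagonally on these copies and fix $\ker(\nu)$. So $\beta \circ \psi$ is a power of $t$ composed with
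\[\HH_{\ast}(\cE) \stackrel{\Delta}{\longrightarrow} \HH_{\ast}(\cE)^{\otimes |P|} \stackrel{m}{\longrightarrow} \HH_{\ast}(\cG_1^{\mathrm{epi}}(\Lambda)),\]
where $\Delta$ is the diagonal and $m$ is the free product.

Let a cyclic group $C$ of order $\ell^a$ permute the $|P|$ tensor factors freely, with the usual signs. The image of $\Delta$ is $C$-invariant, and $m \circ g = m$ for $g \in C$. Choose a homogeneous basis of $\HH_{\ast}(\cE)$, so $C$ permutes the basic tensors up to sign. A basic tensor fixed up to sign by all of $C$ has degree divisible by $\ell^a$. Since $0<q<\ell^a$, every orbit in degree $q$ has size divisible by $\ell$. An invariant element of degree $q$ is a sum of orbit sums, and $m$ takes each of these to a multiple of $\ell$, that is, to $0$.
\end{proof}

\subsection{Proofs of the main theorems}
\label{sec:final}

\begin{theorem}
\label{thm:acyclic}
Let $R$ be $\Q$ or $\F_{\ell}$, and let $L$ be a local system of $R$-vector spaces on $B\cW$. Then \eqref{eqn:themap} is an isomorphism on homology with coefficients in $L$.
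\end{theorem}
\begin{proof}
Fix $k$. If $R=\F_{\ell}$, let $P$ be as in \S \ref{sec:kill}. The categories $\cD(1)$ and $\cW(1)$ are the directed unions of the $\cD_{\cS}(1)$ and the $\cW_{\cS}(1)$, where $\cS$ ranges over the finite admissible sets that contain $P$ when $R=\F_{\ell}$. Fix such an $\cS$. By Lemmas \ref{lem:shift} and \ref{lem:marked}, it is enough to find one $n$ for which
\begin{equation}
\label{eqn:finite}
\HH_k(\cD_{\cS}(n);L) \longrightarrow \HH_k(\cW_{\cS}(n);L)
\end{equation}
is an isomorphism.

Only finitely many semisimple groups $\Lambda$ with factors in $\cS$ have length at most $k+1$. Choose $n$ so that Corollary \ref{cor:rational}, and also Proposition \ref{prop:kill} if $R=\F_{\ell}$, applies to all of them whenever $e \geq n$. Write $\cW' = \cW_{\cS}(n)$, and call its objects of length at most $k+1$ {\em short}.

The category $\cD_{\cS}(n)$ is the Grothendieck construction of the diagram $(\Lambda,e) \mapsto \cE_{e+1}(\Lambda)$ on $\cW'$. Setting $\cH_q(\Lambda,e) = \HH_q(\cE_{e+1}(\Lambda))$, Thomason's theorem \cite{Thomason} gives a spectral sequence
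\[E^2_{pq} = \HH_p(\cW';\cH_q \otimes L) \Longrightarrow \HH_{p+q}(\cD_{\cS}(n);L).\]
The augmentation $\cH_0 \rightarrow R$ is an isomorphism on short objects. By Lemma \ref{lem:length}, we get $E^2_{p0} = \HH_p(\cW';L)$ for $p \leq k$. To prove that \eqref{eqn:finite} is an isomorphism, it remains to show the following.

\begin{claim}
We have $E^2_{pq}=0$ for $p \leq k$ and $0<q\leq k$.
\end{claim}
\begin{proof}[Proof of claim]
Set $\cM = \cH_q \otimes L$. If $R=\Q$, then $\cM$ vanishes on short objects, and Lemma \ref{lem:length} applies.

Assume that $R=\F_{\ell}$. An endofunctor $\Psi$ of $\cW'$ induces a map $\Psi_{\ast}\colon \HH_p(\cW';\cM \circ \Psi) \rightarrow \HH_p(\cW';\cM)$. A natural transformation $\theta\colon \Psi \rightarrow \Psi'$ gives a chain homotopy showing that $\Psi_{\ast} = \Psi'_{\ast} \circ \cM(\theta)_{\ast}$. Applying this to both halves of \eqref{eqn:alphabeta}, we obtain
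\[\cM(\alpha)_{\ast} = (\Phi_P)_{\ast} = (\Sh_{|P|})_{\ast} \circ \cM(\beta)_{\ast}\]
as maps $\HH_p(\cW';\cM \circ \Phi_P) \rightarrow \HH_p(\cW';\cM)$. Proposition \ref{prop:kill} says that on short objects $\cM(\alpha)$ is an isomorphism and $\cM(\beta)$ is zero. By Lemma \ref{lem:length}, the left side is then an isomorphism and the right side is zero. Hence $\HH_p(\cW';\cM)=0$.
\end{proof}

The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Let $\widetilde{W}$ be the universal cover of $B\cW$. Apply Theorem \ref{thm:acyclic} with $L = R[\pi_1(B\cW)]$. It shows that the pullback of \eqref{eqn:themap} to $\widetilde{W}$ is an isomorphism on homology over $\Q$ and over every $\F_{\ell}$, and hence over $\Z$. Since $\widetilde{W}$ is simply connected, the homotopy fiber is acyclic.

Proposition \ref{prop:target} identifies the target. It also shows that the $S$-coordinate of the map on fundamental groups is induced by the cocycle $(K' \subset K) \mapsto c_S(K:K')$ on $\cC(1)$. An element $\phi\colon K_1 \rightarrow K_2$ of $\Comm(F)$ can be represented with both $K_i$ subnormal in $F$, as in the proof of Lemma \ref{lem:comm}. It then corresponds to the loop $F \rightarrow K_1 \cong K_2 \leftarrow F$, on which this cocycle is $c_S(\phi)$.
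\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational} and Corollary \ref{cor:low}]
We have $B\cW \simeq BA \times \widetilde{W}$, and for $i \geq 1$,
\[\pi_{i+1}(\widetilde{W}) = \bigoplus_p K_i(\F_p) \oplus \bigoplus_S \pi_i^s(B\Aut(S)_+).\]
All of these summands are finite, by \cite{QuillenFinite} for the first kind and by Serre's finiteness theorem for the second. So $\widetilde{W}$ is rationally acyclic, which gives Theorem \ref{thm:rational}.

Since \eqref{eqn:themap} is acyclic, $\ker(c)$ has the homology of $\widetilde{W}$. It is therefore perfect and rationally acyclic, and it is the commutator subgroup of $\Comm(F)$. Its Schur multiplier is $\pi_2(\widetilde{W})$. This equals $\Theta$, because $K_1(\F_p) = \F_p^{\times}$ and $\pi_1^s(B\Aut(S)_+) = \Z/2 \oplus \Out(S)^{\mathrm{ab}}$. The K\"unneth formula now gives $\HH_2(\Comm(F);\Z)$.

Finally, $\Aut(F_n)$ is the automorphism group of the object $F_n \rightarrow 1$ of $\cD(1)$. It acts trivially on the image of this object in $\cW$, so the composite $B\Aut(F_n) \rightarrow B\Comm(F_n) \rightarrow B\cW$ is null-homotopic. The second map is a homology isomorphism, so the first is zero on reduced homology.
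\end{proof}

\end{document}
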